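# Finite-time blow-up for two-dimensional ideal magnetohydrodynamics with smooth forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional incompressible ideal MHD equations, on the plane and on the torus, can develop a singularity in finite time. The solution starts from rest, and the forces are smooth in space and time, including at the singular time. The proof uses a small smooth field to steer and shake one Elsässer field relative to the other. This makes their interaction effectively one-way, so that each in turn can amplify the gradient of the other.

## 1. Introduction

Let $\Omega=\mathbb R^2$ or $\mathbb T^2=\mathbb R^2/(2\pi\mathbb Z)^2$. We study
$$
\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla\pi=b\cdot\nabla b+f,\\
&\partial_tb+u\cdot\nabla b=b\cdot\nabla u+g,\qquad \operatorname{div}u=\operatorname{div}b=0 .
\end{aligned}\tag{1}
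$$

**Theorem 1.** *For every $T>0$ there are divergence-free $f,g\in C^\infty(\mathbb R;H^\infty(\Omega))$, vanishing for $t\notin(0,T)$, such that the solution of (1) with $u(0)=b(0)=0$ belongs to $C^\infty([0,T);H^\infty(\Omega))$ and satisfies*
$$
\int_0^T\|\operatorname{curl}u\|_{\rm BMO}\,dt=\int_0^T\|\operatorname{curl}b\|_{\rm BMO}\,dt=\infty .
$$
*The solution stays bounded in $W^{1,r}$ for every $2\le r<\infty$.*

**Previous results.** Lei and Zhou [13] showed that finiteness of the first integral prevents blow-up for MHD with zero viscosity and positive resistivity. They stressed that, in contrast with the Euler equations, singularity formation for MHD without full dissipation was open even in two dimensions.

Two-dimensional global regularity is known with full dissipation [16], with certain partial dissipations [6, 14], and with magnetic diffusion $(-\Delta)^\beta$, $\beta>1$, alone [7, 12]. For the ideal system one has local well-posedness and lifespan bounds (see [9]), a continuation criterion [5], and global solutions near a strong uniform field [4]. Blow-up is known for a one-dimensional model [11].

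Blow-up with smooth forcing has recently been proved for the incompressible porous medium and Boussinesq equations [10, 2, 1], and without forcing for the three-dimensional Euler equations [15, 3]. The last result gives blow-up for three-dimensional MHD by taking $b=0$. In two dimensions, solutions with $b=0$ are global for every smooth force.

To my knowledge, Theorem 1 is the first finite-time singularity for finite-energy smooth solutions of (1) on either domain. It shows that the global regularity theorem for the forced two-dimensional Euler equations fails once a magnetic field is present. The force $g$ is essential to the method. I do not settle the unforced problem, nor the problem with Laplacian resistivity in [13] (see [18]).

**Idea of the proof.** Each Elsässer field $z^\pm=u\pm b$ is transported by the other, so a pair with disjoint supports is steady. Suppose that $z^-$ contains a tiny packet $P$ with a large gradient $A$. Adding a rigid velocity field to $z^+$ moves $P$ rigidly. Because $P$ is tiny, very fast manoeuvres need only a small smooth force.

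We plant a seed $a$ in $z^+$ and steer $P$ so that it stretches $a$. Once $|\nabla a|$ exceeds $A$, the seed would normally destroy $P$. We prevent this by shaking $P$ through random displacements, larger than the wavelength of $a$ and smaller than that of $P$. Then $a$ feels $P$, while $P$ feels only a local average of $a$. When $|\nabla a|$ reaches a high power of $A$, we pull the two apart and exchange their roles.

Building a singularity one scale at a time, with errors absorbed in the force, follows Córdoba and Martínez-Zoroa [10]. A controlled rotation also appears in [1]. Averaging by random shifts is related to regularization by noise [8].

## 2. Reduction to one stage

Let $\mathbb P$ be the Leray projection, $\mathbb Q=1-\mathbb P$, and $J$ the rotation by $\pi/2$. We write $v\cdot\nabla w=(\nabla w)v$ and $\mathcal B(v,w)=\mathbb P(v\cdot\nabla w)$. For divergence-free fields,
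$$
\mathbb Q(v\cdot\nabla w)=\mathbb Q(w\cdot\nabla v)=\nabla\Delta^{-1}\operatorname{tr}(\nabla v\nabla w),
$$
$$
[v,w]:=v\cdot\nabla w-w\cdot\nabla v=\mathcal B(v,w)-\mathcal B(w,v).
$$
Any smooth divergence-free pair $z=(z^+,z^-)$ gives a solution of (1), with $u\pm b=z^\pm$ and
$$
f\pm g=F^\pm[z]:=\partial_tz^\pm+\mathcal B(z^\mp,z^\pm).
$$
We use the norms
$$
|\!|\!|F|\!|\!|_m=\max_{k\le m}\sup_t\|\partial_t^kF\|_{H^m},\qquad
\|v\|_{\mathcal G_N}=\sum_{k\ge0}\frac{\|\nabla^kv\|_{H^2}}{N^k(k!)^2}.
$$
By the Leibniz rule, $\mathcal G_N$ is an algebra, uniformly in $N$. Fixed bump functions are taken in the Gevrey class $\|\nabla^k\chi\|_\infty\le C^{k+1}(k!)^2$. On the torus, $|x|$ is the distance to the origin.

**Definition.** For large $A$ put
$$N=\exp(A^{1/100}),\qquad d=\exp(-\log^2A).$$
An *$A$-state* is a pair which, after a translation and possibly an exchange of its components, has the form $(O^+,O^-+P)$ with the following properties.

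- **(S1)** $O^\pm$ and $P$ are divergence-free, are supported in $B_{1-1/A}$, and have $\mathcal G_N$ norm at most $N$.
- **(S2)** $|\nabla P(0)|=\|\nabla P\|_\infty=A$ in operator norm, $\|P\|_\infty\le\exp(-\log^3A)$, and $\operatorname{supp}P\subset\{|x\cdot n|\le d\}$ for some unit vector $n$.
- **(S3)** $O^\pm=0$ on $B_{d^{1/4}}$, and $\big||x|-|x'|\big|\ge d^{1/4}$ whenever $x\in\operatorname{supp}O^+$ and $x'\in\operatorname{supp}O^-\cup\operatorname{supp}P$.

Every $A$-state is an unforced steady solution.

**Proposition 2.** *For each integer $m\ge2$ there is $A_*(m)$ with the following property. Let $z_0$ be an $A$-state with $A\ge A_*(m)$. Then there is a smooth divergence-free pair $z$, on a time interval of length at most $6/\log A$, which equals $z_0$ near the left endpoint and equals an $A'$-state with $A'\ge A^{300}$ near the right endpoint. Moreover,*
$$
|\!|\!|F[z]|\!|\!|_m\le A^{-1/200},\qquad
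\|z^\pm(t)\|_{W^{1,r}}\le\|z_0^\pm\|_{W^{1,r}}+A^{-1/200}\quad(2\le r\le m).
$$

*Proof of Theorem 1.* For large $A$, an $A$-state is given by $O^\pm=0$ and $P=A\delta\,\phi(x/\delta)$. Here $\delta=\exp(-2\log^3A)$, and $\phi$ is a divergence-free bump with $|\nabla\phi(0)|=\|\nabla\phi\|_\infty=1$. We reach this state from rest through $(0,\chi(t)P)$, with force $(0,\chi'P)$.

Apply Proposition 2 repeatedly. The parameters $A_j$ tend to infinity, so we may let $m=m_j\to\infty$ slowly. Rest at the $j$-th state for time $1/\log A_j$. The total time $T$ is finite. The forces vanish near the junctions and tend to zero with all derivatives as $t\to T$, so their extension by zero is smooth. The $W^{1,r}$ norms stay bounded.

At an $A$-state, $\|\nabla u\|_\infty\ge A/2$ and $\|u\|_{H^3}\le CN^2$. Lemma 3 below, with $\ell=C\log N$, gives $\|\operatorname{curl}u\|_{\rm BMO}\ge A^{99/100}/C$. The same holds for $b$. The rest periods therefore make both integrals diverge. The scaling $z\mapsto\lambda z(\lambda t,x)$ gives any prescribed $T$. ∎

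The rest of the paper proves Proposition 2.

## 3. Parameters and tools

Fix $m$, put $s=4m+10$, and write $\mathcal G=\mathcal G_N$. Constants $C$ may depend on $m$, but not on $A$, the state, or the controls. Throughout, $A$ is sufficiently large.

| Parameter | Role |
|---|---|
| $L=A^{400}$ | bound for the new gradient |
| $p=A^3$ | Lebesgue exponent |
| $h=L^{-20}$ | length of a control step |
| $\tau=1/\log A$ | time scale of the stage |
| $\theta_0=A^{-1/100}$ | rotation rate |
| $\sigma=\exp(-3\log^2L)$ | localization scale |
| $\varepsilon=N^{-\log A}$ | size of the seed |

Write $X\lll Y$ if $X^C=o(Y)$ for every fixed $C$. Then
$$
L\lll d^{-1}\le\sigma^{-1/20}\lll e^{\log^3A}\lll N\lll\varepsilon^{-1}\lll e^A .
$$
Call a quantity *moderate* if it is $O(e^{CA^2})$, and *negligible* if it is $O(e^{-A^{5/2}/C})$. Interpolating between a negligible and a moderate bound gives a negligible bound.

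**Lemma 3.** *Let $\mathcal T$ be a Fourier multiplier with $|\partial^\alpha\mathcal T(\xi)|\le C_\alpha|\xi|^{-|\alpha|}$. Let $\operatorname{div}w=0$ and $\ell\ge2$. Then*
$$
\begin{gathered}
\|\mathcal T\phi\|_\infty\le C\ell\|\phi\|_\infty+C2^{-\ell}\|\phi\|_{H^2},\\
\|[\mathcal T,w\cdot\nabla]\phi\|_\infty\le C\ell\|\nabla w\|_\infty\|\phi\|_\infty+C2^{-\ell}\|w\|_{H^2}\|\phi\|_{H^3},\\
\|\phi\|_\infty\le C\|\phi\|_\ell+C2^{-\ell}\|\phi\|_{H^2},\qquad
\|\phi\|_\ell\le C\|\phi\|_\infty+C2^{-\ell}\|\phi\|_2 .
\end{gathered}
$$
*In the first line $\|\phi\|_\infty$ may be replaced by $\|\phi\|_{\rm BMO}$ (on the torus, if $\phi$ has mean zero).*

*Proof.* Frequencies outside $[2^{-\ell},2^\ell]$ give the Sobolev terms. Each remaining dyadic piece of $\mathcal T$ has a kernel $k$ with $\|k\|_1+\||x|\nabla k\|_1\le C$, and maps BMO to $L^\infty$. Its commutator is
$$\int\nabla k(x-x')\cdot(w(x')-w(x))\,\phi(x')\,dx'.$$
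This gives the first two lines. The last follows from the Bernstein and Hölder inequalities. ∎

Unless stated otherwise, we use this lemma with $\ell=p$ on moderate functions, so the last terms are negligible.

The next lemma removes the pressure from the stretching law. Let $\Lambda=(1-\Delta)^{1/2}$ and
$$
\mathcal C(w,a)=-[\Lambda,w\cdot\nabla]a-(\nabla w)\Lambda a+\Lambda\mathbb Q((\nabla w)a).
$$
If $w,a$ are divergence-free and $\partial_ta+\mathcal B(w,a)=K$, then
$$
(\partial_t+w\cdot\nabla)\Lambda a=(\nabla w)\Lambda a+\mathcal C(w,a)+\Lambda K.\tag{2}
$$

**Lemma 4.** *Let $a,w_1,w_2$ be divergence-free, with $\|w_1\|_{\mathcal G}\le2N$, $\|w_2\|_{C^1}\le2L^{-4}$ and $\|a\|_2\le2\varepsilon$. Assume that $a,w_2$ are moderate in $H^5$. Then*
$$
|\mathcal C(w_1+w_2,a)(x)|\le L^{-2}\|\Lambda a\|_{L^\infty(B(x,\sigma))}+N^C\varepsilon .
$$

*Proof.* We use the standard symbolic calculus and kernel bounds [17, Chapter VI]. Let $\mathcal T$ be a pseudodifferential operator of order zero, each of whose seminorms is $O(N^C)$. The kernel of $\mathcal T\Lambda^{-1}$ is $O(N^{C_0}|x-x'|^{-1})$, its gradient is $O(N^{C_0}|x-x'|^{-2})$, and both decay rapidly. Split this kernel smoothly at distance $N^{-C_0-2}$, and move $\Lambda$ onto the outer part. This gives
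$$
|\mathcal Ta(x)|\le N^{-1}\|\Lambda a\|_{L^\infty(B(x,1/N))}+N^C\varepsilon.\tag{3}
$$

Consider $a\mapsto\mathcal C(w_1,\mathbb Pa)$. The low-frequency parts of $\mathbb P$ and $\mathbb Q$ contribute $O(N^C\varepsilon)$. The rest is a pseudodifferential operator of order one. Put $e=\xi/|\xi|$ and $Z=\nabla w_1$. The principal symbol annihilates $e$ and maps $e^\perp$ to
$$
|\xi|\big(-(e\cdot Ze)e^\perp-Ze^\perp+(e\cdot Ze^\perp)e\big)=-|\xi|(\operatorname{tr}Z)e^\perp=0 .
$$
So the operator has order zero, and (3) applies.

For $w_2$, take a cutoff $\chi$ equal to one on $B(x,\sigma/4)$ and supported in $B(x,\sigma/2)$. The kernels of $\Lambda$, $\nabla\Lambda$ and $\Lambda\mathbb Q$ are square integrable away from the origin. Hence $(1-\chi)a$ contributes $O(\sigma^{-C}\varepsilon)$.

Next, write $\Lambda=\Lambda^{-1}-\sum_k(\Lambda^{-1}\partial_k)\partial_k$ and use $\operatorname{div}((\nabla w_2)v)=\operatorname{tr}(\nabla w_2\nabla v)$. Up to negligible terms, Lemma 3 gives
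$$\|\mathcal C(w_2,\chi a)\|_\infty\le Cp\|w_2\|_{C^1}\|\chi a\|_{C^1}.$$
Finally, $\nabla(\chi a)=\nabla\Lambda^{-1}(\chi\Lambda a)+\nabla\Lambda^{-1}[\Lambda,\chi]a$. Lemma 3 and (3) give
$$\|\chi a\|_{C^1}\le Cp\|\Lambda a\|_{L^\infty(B(x,\sigma))}+N^C\varepsilon .$$
Since $Cp^2L^{-4}\le L^{-3}$, the lemma follows. ∎

Every packet, whatever its shape, can be used to stretch every vector.

**Lemma 5.** *Let $\mathcal K$ be the convex hull of $\{\nabla P(x):|x|\le\sigma\}$. For each unit vector $v_0$ there are $t_*\le2A^{-1/20}$ and a piecewise constant $Z:[0,t_*]\to\mathcal K$ such that the solution of*
$$\dot\Phi=(Z-\theta_0J)\Phi,\qquad\Phi(0)=I,$$
*satisfies $|\Phi(t)|\le A$ on $[0,t_*]$ and $|\Phi(t_*)v_0|\ge10$.*

*Proof.* First omit $\theta_0J$. We claim that the fundamental matrix can reach norm $A^{1/10}$ within time $A^{-1/3}$. Let $Z_0=\nabla P(0)$, which is traceless and has norm $A$.

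Suppose $\det Z_0\le A$. At $t=A^{-1/2}$ we have $e^{tZ_0}-e^{-tZ_0}=2\alpha Z_0$ with $\alpha\ge t/2$. Thus $|e^{tZ_0}|=|e^{-tZ_0}|\ge A^{1/2}/2$.

Otherwise $\det Z_0=\lambda^2>A$, and $\Xi Z_0\Xi^{-1}=\lambda J$ with $|\det\Xi|=1$ and $|\Xi|^2=A/\lambda$. Let $\chi$ be a cutoff to $B_\sigma$ with $\chi(0)=1$, and put $\tilde P=\Xi(\chi P)\circ\Xi^{-1}$, regarded as a field on $\mathbb R^2$. At corresponding points,
$$\nabla\tilde P=\chi\,\Xi\nabla P\,\Xi^{-1}+O(\sigma).$$
The gradient is obtained from the symmetric gradient by a multiplier of degree zero. Lemma 3 with $\ell=C\log N$ therefore gives $|x_1|\le\sigma$ such that $Z_1=\Xi\nabla P(x_1)\Xi^{-1}$ satisfies
$$
\mu:=|\operatorname{sym}Z_1|\ge k^{-1}\max(|Z_1|,\lambda),\qquad k=CA^{1/100}.
$$
In the new coordinates, use $\lambda J$ to rotate a vector to the expanding direction of $\operatorname{sym}Z_1$. Then apply $Z_1$ for time $t=\mu/(2|Z_1|^2)$. The length is multiplied by at least
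$$1+t\mu-t^2|Z_1|^2\ge1+1/(4k^2).$$
This cycle takes time at most $Ck/\lambda$. After $Ck^2\log A$ cycles, the length in the original coordinates has grown by $A^{1/2}$. This proves the claim.

Stop when the fundamental matrix $\Phi_0$ first has norm $A^{1/10}$. Restoring $\theta_0J$ gives a matrix $\Phi_1$ with $\Phi_0^{-1}\Phi_1=I+O(A^{1/5-1/3})$. Its final norm is at least $A^{1/10}/2$.

The mean $\bar Z$ of $\nabla P$ over $B_\sigma$ lies in $\mathcal K$ and has norm at most $C\|P\|_\infty/\sigma\le A^{-1}$. Using $\bar Z$ for time $A^{-1/20}$ takes $v_0$ to a vector $v_1$ with $|v_1|\le2$ and $|v_0\wedge v_1|\ge A^{-6/100}/2$. Hence $\max_i|\Phi_1v_i|\ge A^{4/100}/C$. Use $\Phi_1$ with or without this waiting period, whichever is better. ∎

Fix a smooth radial probability density $\nu$ supported in $B_{1/2}$, and put $\nu_\rho=\rho^{-2}\nu(\cdot/\rho)$.

**Lemma 6.** *Let $\Theta_y$, $|y-y_0|\le\rho<1$, be area-preserving diffeomorphisms of $\Omega$. Suppose that $|\partial_y\Theta_y(x)-R|\le\eta\le1/10$ for a fixed rotation $R$. If $y-y_0$ has density $\nu_\rho$, then*
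$$\|\mathbb E\,\phi\circ\Theta_y\|_r\le\|\nu_\rho*\phi\|_r+C\eta\|\phi\|_r\qquad(1\le r\le\infty).$$

*Proof.* Fix $x$ and put $x_0=\Theta_{y_0}(x)$. The map $y\mapsto\Theta_y(x)$ is injective, has Jacobian $1+O(\eta)$, and equals $x_0+R(y-y_0)+O(\eta\rho)$. Its image contains $B(x_0,\rho/2)$. So the density of $\Theta_y(x)$ differs from $\nu_\rho(\cdot-x_0)$ by at most $C\eta\rho^{-2}\mathbf 1_{B(x_0,2\rho)}$. Apply Young's inequality and use that $\Theta_{y_0}$ preserves area. ∎

## 4. The controlled system

### Controls

Given $\theta(t)\in[0,\theta_0]$ and $\beta(t)\in\mathbb R^2$, define rigid motions $\Gamma_t(x)=R_tx+\gamma(t)$ by
$$\dot R=\theta JR,\qquad\dot\gamma=R\beta,\qquad\Gamma_{-\tau}=\mathrm{id}.$$
Their velocity field is $\kappa+\theta Jx$, where $\kappa=\dot\gamma-\theta J\gamma$.

Let $t_i=ih$ be the *grid times*. The stage has four phases, with grid times $T_1,T_2$ to be chosen in Section 6.

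1. *Start*, $[-\tau,0]$. Here $\beta=0$, and $\theta$ rises from $0$ to $\theta_0$.
2. *Growth*, $[0,T_1]$, with $T_1\le\tau$. Here $\theta=\theta_0$.
3. *Braking*, $[T_1,T_2]$, with $\tau\le T_2-T_1\le2\tau$. Here $\theta$ falls to $0$.
4. *Exit*, $[T_2,T_3]$, with $T_3=T_2+2h$. Here $\theta=0$ and $\gamma=\gamma(T_2)+\Upsilon(t)n_*$, where $n_*=R_{T_2}n$. The function $\Upsilon$ rises from $0$ to $d^{1/2}$ in time $h$ and is then constant.

All ramps are rescalings of a fixed smooth step that is constant near its endpoints. On each step $[t_i,t_{i+1}]$ of phases 2 and 3 we take
$$
\beta(t)=h^{-2}\phi\big(h^{-2}(t-t_i)\big)\,y+\psi(t-t_i)\beta_i,\qquad|y|,|\beta_i|\le L\sigma.\tag{4}
$$
Here $0\le\phi\in C_c^\infty(0,1)$ has integral one, and $\psi\in C_c^\infty(0,h)$ is a standard cutoff equal to one on $[h^2,h-h^2]$. Thus each step consists of a quick *jump* $y$ and a drift $\beta_i$.

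Fix divergence-free fields $E_0,E_1,E_2$ supported in $B_3$ and equal to $Jx,e_1,e_2$ on $B_2$, with $E_0$ tangent to circles. Put
$$V=\kappa_1E_1+\kappa_2E_2+\theta E_0,\qquad U=\kappa+\theta E_0 .$$
Before the exit, $|\gamma|+|\kappa|\le L^C\sigma$. Throughout the stage, $|\gamma|\le2d^{1/2}$ and
$$|\!|\!|V|\!|\!|_{m+1}\le C\theta_0\tau^{-m-1}+L^Cd^{1/2}=o(A^{-1/200}).\tag{5}$$

Let $P_t=R_tP\circ\Gamma_t^{-1}$, and define $O^-_t$ in the same way. The background is
$$\bar z^+=O^++V,\qquad\bar z^-=O^-_t+P_t .$$
By (S3), the supports of $O^+$ and $\bar z^-$ stay disjoint. We have $\partial_t\bar z^-+[V,\bar z^-]=0$. Also $\mathbb PJv=0$ for divergence-free $v$ (of mean zero on the torus), so $\mathcal B(\bar z^-,V)=0$. Therefore
$$F[\bar z]=(\partial_tV,0).$$

### The perturbation

For $t\ge0$ we set
$$z^+=\bar z^++W^++a,\qquad z^-=\bar z^-+W^-+c,\qquad q=P_t+c .$$
Here $a$ is the new packet and $c$ is the disturbance it causes in the old one.

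The field $W$ deals with the far field of the pressure. That far field is tiny and smooth in space, but it may oscillate too fast in time to be put into the force directly.

Let $\Pi=e^{\sigma^2\Delta}$, let $\mathcal S$ be the Fourier projection to $|\xi|\le N^2$, and put $h_0=N^{-6}$. Fix a smooth $\vartheta:[0,\infty)\to[0,1]$ equal to one near $0$ and to zero on $[1,\infty)$. Define
$$
\begin{aligned}
\mathcal N^+&=\mathcal B(q+W^-,a)+\mathcal B(c,W^+),\\
\mathcal N^-&=\mathcal B(a,q+W^-)+\mathcal B(W^+,c),\\
H^\pm&=\Pi\mathcal N^\pm+\mathcal B(\bar z^\mp,W^\pm)+\mathcal B(W^\mp,\bar z^\pm+W^\pm).
\end{aligned}
$$
We solve
$$
\partial_ta=-(1-\Pi)\mathcal N^+,\qquad\partial_tc+[U,c]=-(1-\Pi)\mathcal N^-,\tag{6}
$$
$$
W^\pm(t)=-\int_0^t\vartheta\Big(\frac{t-t'}{h_0}\Big)\mathcal SH^\pm(t')\,dt'.\tag{7}
$$
The data are $c(0)=0$ and a divergence-free $a(0)=a_0\in C_c^\infty(B_\sigma)$ with $\|a_0\|_2\le\varepsilon$, specified in Section 6.

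For $(a,c)$ in the unit ball of $C_tL^2$, equation (7) is a contraction for band-limited $W$, by the bounds used for (10) below. It makes $W$ a smooth causal function of $(a,c)$ with values in every $H^k$. Then (6) is the Elsässer system with smoothing and lower-order terms.

The usual energy method gives a unique smooth divergence-free solution, depending smoothly on the control parameters. It continues while $(a,c)$ is bounded in $H^s$ and small in $L^2$. On the torus, $a,c,W$ have mean zero.

Substitution gives
$$
\begin{aligned}
F^+[z]&=\partial_tV+\mathcal J^++(1-\mathcal S)H^++\mathcal B(O^-_t,a)+\mathcal B(c,O^++V),\\
F^-[z]&=\mathcal J^-+(1-\mathcal S)H^-+\mathcal B(a,O_t^-)+\mathcal B(O^++V-U,c)+\mathcal B(c,U),
\end{aligned}\tag{8}
$$
where
$$\mathcal J^\pm=-h_0^{-1}\int_0^t\vartheta'\Big(\frac{t-t'}{h_0}\Big)\mathcal SH^\pm(t')\,dt'.$$

## 5. Estimates

In this section the controls are arbitrary, subject to Section 4. We work on a time interval starting at $0$ on which
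$$
\|a\|_{H^s}+\|c\|_{H^s}\le e^{A^2},\qquad\|\nabla a\|_\infty\le L,\qquad\|\nabla c\|_\infty\le L^{-4}.\tag{9}
$$

### Size and localization

Let $\mathcal R=\{|x\cdot n_*|\le Ld,\ |x\cdot n_*^\perp|\le L\sqrt\sigma\}$.

**Lemma 7.** *Under (9) the following hold.*

(a) *$\|a\|_2\le2\varepsilon$, $\|c\|_2\le L\varepsilon$, $\|W\|_{\mathcal G}+\|\Pi\mathcal N\|_{\mathcal G}\le\varepsilon$, and $\|a\|_\infty+\|c\|_\infty\le\varepsilon^{2/5}$.*

(b) *$a$ and $c$ are negligible in $H^{s-1}(\{|x|>d^{1/4}/2\})$.*

(c) *On $[T_3-h,T_3]$, $a$ is negligible in $L^2$ outside $\mathcal R$, and $c$ is negligible in $L^2$ outside $\mathcal R+d^{1/2}n_*$. On the same interval, $\||a||q|\|_1$ and $\|W\|_{\mathcal G}$ are negligible.*

*Proof.* (a) Writing $\mathcal B$ in divergence form gives
$$
\|\Pi\mathcal B(v,w)\|_{\mathcal G}\le\sigma^{-5}\||v||w|\|_1,\qquad
\|\mathcal S\mathcal B(v,w)\|_{\mathcal G}\le CN^2\|v\|_{\mathcal G}\|w\|_{\mathcal G}.
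$$
Also $\|\bar z^\pm\|_{\mathcal G}\le3N$. So, while $\|a\|_2,\|c\|_2,\|W\|_{\mathcal G}\le1$,
$$
\|W(t)\|_{\mathcal G}\le\sup_{[(t-h_0)_+,\,t]}\big(N^{-5}\||a||q|\|_1+N^{-1}\|W\|_{\mathcal G}\big).\tag{10}
$$
Assume the first two bounds in (a). Then $\|q\|_2\le\sigma^6$, so $\|W\|_{\mathcal G}\le N^{-5}\varepsilon$ and $\|\Pi\mathcal N\|_{\mathcal G}=o(\varepsilon)$. The transport terms are skew, and hence
$$\tfrac d{dt}\|a\|_2=o(\varepsilon),\qquad\tfrac d{dt}\|c\|_2\le\|c\|_2+CA\varepsilon .$$
A continuity argument gives the $L^2$ bounds. Interpolation with (9) gives the $L^\infty$ bounds.

(b), (c) Let $\varphi$ be bounded with Lipschitz constant at most $1/\sigma$. The operators $\Pi$, $\sigma\nabla\Pi$ and $\mathcal T=(1-\Pi)\mathbb Q$ are uniformly bounded in the norm $\|e^\varphi\cdot\|_2$. To see this for $\mathcal T$, note that
$$\mathcal T=-\nabla\operatorname{div}\int_0^{\sigma^2}e^{t\Delta}\,dt$$
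has kernel $O(|x|^{-2}e^{-|x|^2/8\sigma^2})$, periodized on the torus. Thus Schur's test applies to $e^\varphi\mathcal Te^{-\varphi}-\mathcal T$.

For $(w,v)=(q+W^-,a)$ and $(w,v)=(a+W^+,c)$ we have $\|w\|_\infty\le\sigma$ and
$$(1-\Pi)\mathcal B(w,v)=w\cdot\nabla v-\Pi\operatorname{div}(v\otimes w)-\mathcal T(v\cdot\nabla w).$$
Take weights $\varphi^\pm$ as above, with $\varphi^+$ independent of time. Then $I^+=\|e^{\varphi^+}a\|_2$ and $I^-=\|e^{\varphi^-}c\|_2$ satisfy
$$
\begin{aligned}
\dot I^+&\le CLI^++C\|e^{\varphi^+}c\cdot\nabla W^+\|_2,\\
\dot I^-&\le\big(CL+\|(\partial_t+U\cdot\nabla)\varphi^-\|_\infty\big)I^-+C\|e^{\varphi^-}a\cdot\nabla(P_t+W^-)\|_2 .
\end{aligned}\tag{11}
$$

Before the exit, use truncations of $\varphi^\pm=|x|/\sigma$. Since $E_0\cdot\nabla|x|=0$ and $|\kappa|\le L^C\sigma$, we get $\|e^{|x|/\sigma}(a,c)\|_2\le\exp(L^C)$. Hölder's inequality and (a) then give
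$$\|e^{2|x|/\sqrt\sigma}a\|_2+\|e^{2|x|/\sqrt\sigma}c\|_2\le1.\tag{12}$$

During the exit, use
$$
\varphi^+=\min\Big(\frac{|x\cdot n_*|}d+\frac{|x\cdot n_*^\perp|}{\sqrt\sigma},\ d^{-2/3}\Big),\qquad\varphi^-=\varphi^+(x-\Upsilon n_*).
$$
These weights are constant outside a small disc, so they also make sense on the torus. They satisfy
$$(\partial_t+U\cdot\nabla)\varphi^-=0,\qquad|\varphi^+-\varphi^-|\le\Upsilon/d\le\varphi^++\varphi^- .$$
On $\operatorname{supp}P_t$ we have $|x\cdot n_*-\Upsilon|\le2d$. Hence $\varphi^-\le\varphi^++2$ and $\varphi^+\ge\Upsilon/d-2$ there.

Put $I=I^++I^-$. By (12), $I(T_2)\le1$. As long as $I\le3$, these inequalities give
$$\||a||q|\|_1\le Ce^{-\Upsilon/d}.$$
The quantity $\Upsilon/d$ changes by less than one in time $h_0$. So (10), with $\Upsilon=0$ before $T_2$, gives $\|W\|_{\mathcal G}\le CN^{-5}e^{-\Upsilon/d}$.

Now (11) yields $\dot I\le CLI$. Thus $I\le2$ throughout the exit. Together with (12) and interpolation, this proves (b) and (c). ∎

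### Evolution of derivatives

Put
$$w^-=q+W^-,\qquad w^+=U+a+W^+,\qquad D^\pm=\partial_t+w^\pm\cdot\nabla .$$
Write $\omega_a,\omega_c$ for the curls of $a,c$, and define
$$\mathcal E=\|a\|_{H^s}^2+L^2\|\nabla^{s-1}\omega_c\|_2^2+e^A .$$
Then $c,q,w^-$ have $H^s$ norm at most $C\mathcal E^{1/2}/L$. For $1\le j\le s$ let
$$r_j=\frac{2(s-1)}{j-1},\qquad G_j=L\big(\mathcal E^{1/2}/L\big)^{(j-1)/(s-1)},$$
with $r_1=\infty$. By the Gagliardo–Nirenberg inequality, $\|\nabla^j(a,q,w^\pm)\|_{r_j}\le CG_j$. Below, $\star$ denotes a bilinear product with constant coefficients.

**Lemma 8.** *Under (9),*
$$\|D^-\nabla^ja\|_{r_j}+\|D^+\nabla^jq\|_{r_j}\le L^2G_j,\qquad\tfrac d{dt}\|a\|_{H^s}^2\le CA\mathcal E,\tag{13}$$
$$D^-\omega_a=\nabla q\star\nabla a+O_{L^\infty}(\varepsilon^{1/3}),\qquad D^+\omega_c=\nabla a\star\nabla q+O_{L^\infty}(\varepsilon^{1/3}),\tag{14}$$
$$D^+\nabla^{s-1}\omega_c=\sum_{j=1}^s\nabla^ja\star\nabla^{s+1-j}q+O_{L^2}(\mathcal E^{1/2}/L).\tag{15}$$

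*Proof.* Equations (6) can be written as
$$D^-a=\mathbb Q(a\cdot\nabla q)+K^+,\qquad D^+q=\mathbb Q(a\cdot\nabla q)+q\cdot\nabla U+K^-,$$
where
$$
\begin{aligned}
K^+&=\mathbb Q(a\cdot\nabla W^-)-\mathcal B(c,W^+)+\Pi\mathcal N^+,\\
K^-&=\mathbb Q(c\cdot\nabla W^+)-\mathcal B(a,W^-)+W^+\cdot\nabla P_t+\Pi\mathcal N^- .
\end{aligned}
$$
By Lemmas 3 and 7, each term of $K^\pm$ is $O(N^C\varepsilon)$ in $C^1$ and $O(N^C\varepsilon\mathcal E^{1/2})$ in $H^s$.

Apply $\nabla^j$. The commutators are products of derivatives of orders $l$ and $j+1-l$, with $1\le l\le j$. The pressure term is a singular integral of such products. Since $G_lG_{j+1-l}=LG_j$, the first estimate in (13) follows from the Hölder and Calderón–Zygmund inequalities, using Lemma 3 when $j=1$.

The second is the usual energy estimate, because
$$\|\nabla w^-\|_\infty\|a\|_{H^s}+\|\nabla a\|_\infty\|w^-\|_{H^s}\le CA\mathcal E^{1/2}.$$

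For (14) and (15), take the curl of (6), and then $s-1$ further derivatives. The remainders containing $W$ or $\Pi$ are bounded like $K^\pm$. Those containing undifferentiated $a$ are $a\cdot\nabla\operatorname{curl}P_t$ and $a\cdot\nabla\nabla^{s-1}\operatorname{curl}P_t$, which are $O(N^C\varepsilon^{2/5})$.

The only other remainder is $\operatorname{curl}[U,c]-U\cdot\nabla\omega_c$. Its $H^{s-1}$ norm is at most $C\|c\|_{H^s}$. It vanishes on $B_2$, where $U$ is rigid, so it is negligible in $L^\infty$ by Lemma 7(b). ∎

Set $\tilde\omega=\omega_a$ during growth. After $T_1$, continue it by $D^-\tilde\omega=0$. Define
$$\mathcal F=\log\mathcal E+L^{10}\|\omega_c\|_p^2+\|\omega_a-\tilde\omega\|_p^2 .$$
Call a grid time $t_i$ *good* if (9) holds up to $t_i$, $\mathcal F(t_i)\le A^{3/2}$, and $\|\tilde\omega(t_i)\|_p\le2A^{350}$.

*If $t_i$ is good, then (9) holds up to $t_i+2h$ for every choice of controls.* Indeed, while (9) holds on this interval, Lemma 8 gives $\dot{\mathcal E}\le CL^2\mathcal E$. It also shows that $\|\omega_a\|_p$ and $\|\omega_c\|_p$ change by $O(hL^2)$. By Lemma 3,
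$$\mathcal E\le2e^{A^{3/2}},\qquad\|\nabla a\|_\infty\le CA^{353},\qquad\|\nabla c\|_\infty\le CA^4L^{-5}.\tag{16}$$
These bounds strictly improve (9).

### Choosing a jump

Fix a good time $t_i$ and the drift $\beta_i$. We regard the solution on $[t_i,t_{i+1}]$ as a function of the jump $y$. Let $X^\pm$ be the flows of $w^\pm$ starting at time $t_i$. The map
$$\Theta_y=(X^-)^{-1}\circ X^+$$
records which particle carrying $a$ meets a given particle carrying $q$.

**Lemma 9.** *For $t\in[t_i+h^2,t_{i+1}]$,*
$$\partial_y\Theta_y=R_{t_i}+O(hL),\qquad\partial_y(\Theta_y^{-1})=-R_{t_i}+O(hL).$$

*Proof.* A prime denotes a derivative in one component of $y$. We have
$$|\gamma'|\le1,\qquad\int|\kappa'|\,dt\le2,\qquad P_t'=-\gamma'\cdot\nabla P_t,\qquad\|\bar z'\|_\infty\le CN^2 .$$
Let $\mathcal X_2$ be the supremum over the step of $\|a'\|_2+\|c'\|_2$. Since $a,c,q,W$ are $O(\sigma^6)$ in $L^2$,
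$$\|\Pi\mathcal N'\|_{\mathcal G}\le1+\mathcal X_2+\|W'\|_2 .$$
Differentiate (7) and absorb the term $Ch_0N^3\sup\|W'\|_2$. This gives $\|W'\|_2\le CN^{-6}(1+\mathcal X_2)$. Bernstein's inequality then gives $\|W'\|_{C^1}\le1+\mathcal X_2$.

The differentiated equations are
$$
\begin{aligned}
D^-a'={}&\mathbb Q(a'\cdot\nabla w^-)-\mathcal B((w^-)',a)-\mathcal B(c,W^+)'+(\Pi\mathcal N^+)',\\
D^+c'={}&-\kappa'\cdot\nabla c+c'\cdot\nabla U+\mathbb Q(c'\cdot\nabla(a+W^+))\\
&-\mathcal B((a+W^+)',c)-\mathcal B(a,P_t+W^-)'+(\Pi\mathcal N^-)',
\end{aligned}
$$
with zero data at $t_i$. The right sides have order zero in $a',c'$. In the $H^k$ energy estimate, the top-order coefficient is $O(L)$ and the others are moderate. Induction on $k$ shows that $a',c'$ are moderate in $H^3$.

We may therefore use Lemma 3. Let $\mathcal X$ be the supremum over the step of the norm of $(a',c')$ in $L^2\cap L^\infty$. By (9) and Lemma 7(b), $\|\nabla c\|_{L^2\cap L^\infty}\le1$. Integration along the flows gives
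$$\mathcal X\le C+ChpL(\mathcal X+A),$$
so $\mathcal X\le C$.

Hence $(w^-)'$ and $(w^+)'-\kappa'$ are $O(A)$. The variational equations give, for $t\ge t_i+h^2$,
$$\nabla X^\pm=I+O(hL),\qquad\partial_yX^-=O(hL),\qquad\partial_yX^+=R_{t_i}+O(hL).$$
The chain rule finishes the proof. ∎

The next lemma is the key estimate. Although $|\nabla a|$ may be far larger than $A$, only the rate $A$ appears.

**Lemma 10.** *Let $t_i$ be good and $|y_0|\le L\sigma/2$. Put $\rho=N^{-4}$ during growth and $\rho=\sigma$ during braking. Then some jump with $|y-y_0|\le\rho$ gives*
$$\mathcal F(t_{i+1})\le\mathcal F(t_i)+CAh .$$

*Proof.* Let $y-y_0$ have density $\nu_\rho$. We prove the inequality in expectation. In the bounds below, $\mathcal E$ and $G_j$ are evaluated at $t_i$.

Take $j=k=1$ and $r=\infty$, or $j+k=s+1$ and $r=2$. By (13),
$$
(\nabla^ja\star\nabla^kq)(t)\circ X^+=\big(\nabla^ja(t_i)\circ\Theta_y\big)\star\nabla^kq(t_i)+O_{L^r}(hL^2G_jG_k).
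$$
Lemma 7(a) gives $\|\nu_\rho*\nabla^ja(t_i)\|_{r_j}\le N^C\varepsilon\le h$. For $t\ge t_i+h^2$, Lemmas 6 and 9 therefore give
$$\big\|\mathbb E\,(\nabla^ja\star\nabla^kq)(t)\circ X^+\big\|_r\le ChL^2G_jG_k.\tag{17}$$
During braking we also have $\|\nu_\sigma*\nabla q\|_\infty\le C\|q\|_\infty/\sigma\le h$. The same argument with $\Theta_y^{-1}$ then gives
$$\big\|\mathbb E\,(\nabla q\star\nabla a)(t)\circ X^-\big\|_\infty\le ChL^4.\tag{18}$$

Let $\zeta_0,\zeta_1,\zeta_2$ be the increments over the step of
$$(\nabla^{s-1}\omega_c)\circ X^+,\qquad\omega_c\circ X^+,\qquad(\omega_a-\tilde\omega)\circ X^- .$$
During growth, $\zeta_2=0$. Integrate (14) and (15), using (17) and (18) except on the first interval of length $h^2$. Passing from $L^\infty$ to $L^p$ by Lemma 3, we obtain
$$
\begin{aligned}
\|\zeta_0\|_2&\le ChL\mathcal E^{1/2},&\|\mathbb E\zeta_0\|_2&\le Ch\mathcal E^{1/2}/L,\\
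\|\zeta_l\|_p&\le ChL^2,&\|\mathbb E\zeta_l\|_p&\le Ch^2L^4\qquad(l=1,2).
\end{aligned}
$$

For $2\le r<\infty$, the second derivative of $t\mapsto\|\phi+t\zeta\|_r^2$ is at most $2(r-1)\|\zeta\|_r^2$. So, for deterministic $\phi$,
$$\mathbb E\|\phi+\zeta\|_r^2\le\|\phi\|_r^2+2\|\phi\|_r\|\mathbb E\zeta\|_r+(r-1)\mathbb E\|\zeta\|_r^2 .$$
The flows preserve area. Taking $r=2$ and using (13) gives $\mathbb E\mathcal E(t_{i+1})\le(1+CAh)\mathcal E(t_i)$.

Taking $r=p$ shows that the other two terms of $\mathcal F$ increase in expectation by at most $Cph^2L^{14}\le h$. Jensen's inequality for the logarithm completes the proof. ∎

## 6. Growth of the new packet

### The seed

Let $v=\Lambda a$ and
$$M(t)=\max_xe^{-|x|/\sigma}|v(t,x)|.$$
Apply (2) and Lemma 4 with $w_1=P_t+W^-$, $w_2=c$ and $K=\Pi\mathcal N^+-\mathcal B(c,W^+)$. Note that $\|w^-\|_\infty\le\sigma/L$. Along any trajectory $Y$ of $w^-$, the vector $\tilde v=e^{-|Y|/\sigma}v(t,Y)$ therefore satisfies
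$$\dot{\tilde v}=\nabla P_t(Y)\tilde v+O(L^{-1}M+N^{C_1}\varepsilon).\tag{19}$$
The constant $C_1$ does not depend on $a_0$.

Fix a divergence-free bump $\phi_0$ with $((-\Delta)^{1/2}\phi_0)(0)\neq0$, and take
$$a_0(x)=\varepsilon\,\phi_0(N^{C_1+2}x).$$
Then $M(0)\ge N^{C_1+1}\varepsilon$ and $\|a_0\|_{H^s}\le N^C\varepsilon$. In particular, $\mathcal F(0)\le2A$ and $t_0=0$ is good.

We end the growth phase at the first grid time $T_1$ with
$$\|\omega_a(T_1)\|_p\ge A^{350}.$$
On each step we prescribe $y_0$ and $\beta_i$, and then choose $y$ by Lemma 10.

By induction, every grid time $t_i\le3\tau$ of phases 2 and 3 is then good. Indeed, $\mathcal F(t_i)\le CA$. The norm $\|\tilde\omega\|_p$ changes by less than one per step during growth, and is constant afterwards. It remains to prescribe $y_0,\beta_i$ so that $T_1\le\tau$.

### Holding a particle at a chosen point of $P$

For a trajectory $Y$ of $w^-$, its position $\hat Y=\Gamma_t^{-1}Y$ relative to $P$ satisfies
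$$\dot{\hat Y}=P(\hat Y)-\theta_0J\hat Y-\beta+O(\varepsilon^{1/3}).\tag{20}$$
Given $|x_i|\le\sigma$, set $\beta_i=P(x_i)-\theta_0Jx_i$.

Drop the error in (20). The solution at time $t_i+h^2$ is then $\hat Y(t_i)-y$ plus a term with Lipschitz constant $O(Ah^2)$ in $y$. By contraction, it equals $x_i$ for some $y=y_0$ with
$$|y_0|\le2(|\hat Y(t_i)|+\sigma).$$
It then stays at $x_i$ until $t_{i+1}-h^2$.

For every $|y-y_0|\le N^{-4}$, the true solution is within $CN^{-4}$ of this one. Since $\|\nabla^2P\|_\infty\le CN^3$,
$$
\nabla P(\hat Y)=\nabla P(x_i)+O(N^{-1})\ \text{ on }[t_i+h^2,t_{i+1}-h^2],\qquad|\hat Y(t_{i+1})|\le2\sigma.\tag{21}
$$

### Doubling

We divide the growth phase into rounds. A round begins at a grid time where $M=\mu\ge M(0)$. It ends at the first grid time where $M\ge2\mu$, or at $T_1$ if that comes sooner.

By (19), $M+\mu$ grows by at most a factor $1+CAh$ in one step. So $M\le3\mu$ throughout the round. We claim that the controls can be chosen so that the round lasts at most $3A^{-1/20}$.

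Follow a trajectory $Y$ that attains the maximum defining $M$ at the start of the round. Since $\|v\|_\infty\le L^2$ and $\mu\ge\varepsilon$, it starts within $\sigma\log(L^2/\varepsilon)$ of the origin. Hence $|Y|\le A\sigma$ throughout the round.

At each grid time we have $|\gamma|\le2A\sigma$. This is clear at $t_0$, and otherwise follows from (21) for the particle followed on the preceding step. Thus $|\hat Y(t_i)|\le3A\sigma$, so all the jumps satisfy (4) and the hypothesis of Lemma 10.

Measure time from the start of the round, and put $\xi=\mu^{-1}R_t^{-1}\tilde v$. By (19),
$$\dot\xi=(\nabla P(\hat Y)-\theta_0J)\xi+O(L^{-1}),\qquad|\xi(0)|=1,\quad|\xi|\le3 .$$
Take $Z$ and $\Phi$ from Lemma 5 with $v_0=\xi(0)$. Extend $Z$ within $\mathcal K$ to the next grid time. At that time $|\Phi v_0|\ge9$.

Let $\bar Z_i\in\mathcal K$ be the mean of $Z$ on the $i$-th step. By the definition of $\mathcal K$, we can choose $|x_i|\le\sigma$ so that $\nabla P(x_i)-\bar Z_i$ has nonpositive inner product with
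$$\sum_{l<i}(\nabla P(x_l)-\bar Z_l).$$
These partial sums are then $O(A\sqrt i)$. Hold the particle at $x_i$ during the $i$-th step. By (21),
$$\Sigma(t):=\int_0^t(\nabla P(\hat Y)-Z)\,dt'=O(A\sqrt h)=O(L^{-1}).$$
Therefore
$$\frac d{dt}(\xi-\Sigma\xi)=(Z-\theta_0J)(\xi-\Sigma\xi)+O(A/L).$$
Since $|\Phi^{\pm1}|\le2A$, Duhamel's formula gives $\xi=\Phi v_0+O(A^3/L)$. If the round lasted until the end of the interval on which $Z$ is defined, we would have $|\xi|\ge8$. This contradicts $|\xi|\le3$ and proves the claim.

We have $M(0)\ge\varepsilon$ and $M\le L^2$. So there are at most $CA^{1/100}\log A$ rounds, and
$$T_1\le CA^{-1/25}\log A\le\tau .$$

### Braking and exit

During braking, take $y_0=\beta_i=0$ and choose each jump by Lemma 10. Then $T_2$ is good, so (9) and (16) hold through the exit.

We have $\|\tilde\omega\|_p\ge A^{350}$ and $\|\omega_a-\tilde\omega\|_p\le A$ at $T_3$. Lemma 3 and (16) give
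$$A^{350}/C\le\|\nabla a(T_3)\|_\infty\le CA^{353}.\tag{22}$$

## 7. Completion of the stage

**The force on $[0,T_3]$.** Lemma 7 gives $\|H^\pm\|_2\le N^C\varepsilon$. Since $\vartheta'$ vanishes near zero, every time derivative of $\mathcal J^\pm$ falls on the kernel. These functions are also band-limited, so
$$|\!|\!|\mathcal J^\pm|\!|\!|_m\le N^C\varepsilon .$$

Apart from $\partial_tV$ and $\mathcal J^\pm$, every term in (8) is negligible in $L^2$:

- For $(1-\mathcal S)H^\pm$, use the bound $\|(1-\mathcal S)\nabla\phi\|_2\le N^2(k^2/N)^k\|\phi\|_{\mathcal G}$ with $k=\lceil A^3\rceil$.
- For the terms containing $O^+$, $O_t^-$ or $V-U$, use Lemma 7(b).
- For $\mathcal B(c,U)=\mathbb P((\nabla U-\theta J)c)$, the coefficient vanishes on $B_2$, so Lemma 7(b) applies again. The same holds for $\mathcal B(c,V)$.

Repeated differentiation of (6) and (7) shows that $\partial_t^k(a,c,W)$ is moderate in $H^{s-k}$ for $k\le2m+4$. The terms just listed are thus moderate in $|\!|\!|\cdot|\!|\!|_{2m+4}$. By interpolation in space and time, they are negligible in $|\!|\!|\cdot|\!|\!|_m$. With (5), this gives
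$$|\!|\!|F[z]|\!|\!|_m=o(A^{-1/200})\quad\text{on }[0,T_3].$$

**The new state.** Write $a(T_3)=\nabla^\perp\psi_a$ near $2\mathcal R$, where $\psi_a$ has mean zero on $2\mathcal R\setminus\mathcal R$. By Lemma 7(c) and Poincaré's inequality, $\psi_a$ is negligible in $H^1$ on that set.

Cut $\psi_a$ off there, and mollify with a Gevrey bump at scale $e^{-A^{5/2}}$. Let $P'$ be the perpendicular gradient of the result. It is supported in $3\mathcal R$. It differs from $a(T_3)$ negligibly in $L^2$, and hence in $H^{s-1}$. Construct $\tilde c$ from $c(T_3)$ in the same way, with support in $3\mathcal R+d^{1/2}n_*$. Set
$$z_1=\big(O^++P',\ O^-_{T_3}+P_{T_3}+\tilde c\big),\qquad A'=\|\nabla P'\|_\infty .$$
By (22), $A^{300}\le A'\le L$. Exchange the components, and move the origin to a maximum point of $|\nabla P'|$. This is a translation by $O(Ld)$. Let $N',d'$ be the parameters attached to $A'$. We check that $z_1$ is an $A'$-state with packet $P'$.

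- **(S1)** The old supports have moved outward by at most $3d^{1/2}\le1/A-1/A'$. Since $N'\ge e^{A^3}$, all the $\mathcal G_{N'}$ norms are at most $2N+Ce^{2A^{5/2}}\le N'$.
- **(S2)** We have $\|P'\|_\infty\le2\varepsilon^{2/5}\le\exp(-\log^3L)$. The support lies in a strip of half-width $6L\sqrt\sigma\le\exp(-\log^2L)\le d'$.
- **(S3)** The support of $P'$ lies within $O(Ld)$ of the origin. Those of $P_{T_3}$ and $\tilde c$ are at distance at least $d^{1/2}-O(Ld)$ from the origin, and $\operatorname{supp}\tilde c\subset B_{2d^{1/2}}$. The old radii have changed by at most $3d^{1/2}$. Thus every distance required in (S3) is at least $d^{1/2}/2\ge(d')^{1/4}$.

**Joining the ends.** We use Borel's construction. Given divergence-free $e_k\in H^\infty$, put
$$e(t)=\sum_{k\ge0}\chi(t/\tau_k)\frac{t^k}{k!}e_k,$$
where $\chi\in C_c^\infty(-1,1)$ equals one near zero. Take $\tau_k=\tau$ for $k\le m+2$, and take the other $\tau_k$ sufficiently small. Then $e$ is smooth, $\partial_t^ke(0)=e_k$ for all $k$, and
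$$|\!|\!|e|\!|\!|_{m+2}\le C\tau^{-m-2}\max_{k\le m+2}\|e_k\|_{H^{m+2}}+\varepsilon .$$

At $t=0$, equations (6) and (7) express each time derivative of $z-\bar z$ as a finite sum of multilinear terms, each containing $a_0$. Those of order at most $m+2$ are $O(N^C\varepsilon)$ in $H^{m+2}$. We extend $z-\bar z$ to $[-\tau,0]$ by Borel's construction. Then $z=z_0$ near $-\tau$. On $[-\tau,0]$ the force differs from $(\partial_tV,0)$ by $O(N^C\varepsilon)$ in $|\!|\!|\cdot|\!|\!|_m$.

On $[T_3-h,T_3]$ we have $U=V=0$. By Lemma 7(c) and (6), $\partial_ta$ and $\partial_tc$ are negligible there in $H^{-3}$, and hence in $L^2$. So $z-z_1$ is negligible in $L^2$ on this interval. By interpolation it is negligible in $|\!|\!|\cdot|\!|\!|_{m+2}$. We extend it to $[T_3,T_3+\tau]$ by Borel's construction. Then $z=z_1$ near the right endpoint. Since $z_1$ is steady and moderate in $H^s$, the force on this interval is negligible.

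The whole stage has length at most $6\tau$, and its force satisfies the required bound.

Finally, rigid motions preserve the $W^{1,r}$ norm of $O^-+P$. For $2\le r\le m$, (9) and Lemma 7 give $\|(a,c)\|_{W^{1,r}}\le CLd^{1/(2r)}$. The fields $V$, $W$ and the two extensions are also $o(A^{-1/200})$ in $W^{1,r}$. This proves Proposition 2, and with it Theorem 1. ∎
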